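\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof}\ \ }
\newcommand{\eop}{$\Box$\par\medskip}
\title{The order of the free Burnside group\\ of exponent four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the order of the free Burnside group $B(m,4)$ for every number $m$ of generators.
\end{abstract}

\noindent{\footnotesize 2020 Mathematics Subject Classification: 20F50, 20F40, 20D15}

\section{Introduction}

The free Burnside group $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$th powers. In 1902 Burnside \cite{Bu} asked whether it is finite and, if so, what its order is. The exponents $n>1$ for which it is known to be finite for all $m$ are $2,3,4$ and $6$. The order of $B(m,2)$ is $2^m$, that of $B(m,3)$ was found by Levi and van der Waerden \cite{LW}, and that of $B(m,6)$ is given in M. Hall's paper \cite{Ha}.

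For exponent $4$, finiteness is a theorem of Sanov \cite{Sa}, but the order has been known only for $m\le5$. The values for $m=2,3,4,5$ are
\begin{equation}\label{known}
2^{12},\qquad 2^{69},\qquad 2^{422},\qquad 2^{2728}.
\end{equation}
They can be found in Tobin \cite{To}, Bayes, Kautsky and Wamsley \cite{BKW}, Havas and Newman \cite{HN} and Newman and O'Brien \cite{NO}, the last three being the results of machine computations. For general $m$, Mann \cite{Ma} showed that $\log_2|B(m,4)|$ lies between $\frac12 4^m$ and $\frac12(4+2\sqrt2)^m$. The nilpotency class is $3m-2$ for $m\ge3$, by Gupta and Newman \cite{GN} and Razmyslov \cite{Ra}. We refer to \cite{VL} for background and to \cite{Sp} for recent work on varieties of exponent $4$.

Here we answer Burnside's question on the order for exponent $4$. We prove that for all $m\ge1$
\begin{align*}
\log_2|B(m,4)|={}&\frac{(4+2\sqrt2)^m-(4-2\sqrt2)^m}{4\sqrt2}+(m-1)2^m+1\\
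&-\binom m2-\binom m3-\binom m4.
\end{align*}
The proof relies on the published values (\ref{known}), and on no other machine computation. We obtain a lower bound that is attained in ranks $4$ and $5$. This tells us enough about the laws in five variables to prove a matching upper bound in every rank.

Several ingredients come from earlier work. The use of a ring with the relations $(g-1)^3=0$ goes back to Gupta and Weston \cite{GW}, and the linearisations of these relations give Vaughan-Lee's identities \cite{VL}. The method of trace identities is due to Razmyslov, who proved that the variety of exponent $4$ is not solvable \cite{Ra}. Groups generated by operators $1+\mathrm{ad}(y)$ with square-zero coefficients, on the three-dimensional simple Lie algebra of characteristic $2$, appear in Noce, Tracey and Traustason \cite{NTT}. The relation $\kappa=0$ that we impose is the one underlying the category $\mathrm{Ver}_4$ of Benson and Etingof \cite{BE}. We prove what we need about all of these.

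\section{A group of exponent $4$ and its invariant forms}

Vector spaces are over the field $\F$ of order $2$, operators act on the right, and $\log$ means $\log_2$. Let $V=\F e_++\F e_-$ carry the alternating form with $\langle e_+,e_-\rangle=1$. Put $W=\F e_0\oplus V$, write its elements as $x=x^0e_0+\bar x$, and define
$$x\cdot y=x^0y^0+\langle\bar x,\bar y\rangle,\qquad [x,y]=\langle\bar x,\bar y\rangle e_0+x^0\bar y+y^0\bar x.$$
Then $[x,y]\cdot w=\det(x,y,w)$ and $[[x,y],w]=(x\cdot w)y+(y\cdot w)x$, so $W$ is a Lie algebra. Let $\hat y$ and $x\otimes y$ be the operators $v\mapsto[v,y]$ and $v\mapsto(v\cdot x)y$. Write $a^*$ for the adjoint of an operator $a$, and $\partial a=a+a^*$. We have $\hat y^*=\hat y$ and
\begin{gather}
\partial(x\otimes y)=\widehat{[x,y]},\qquad \hat x\hat y=y\otimes x+(x\cdot y),\label{basic}\\
[xa,y]+[x,ya]=[x,y](\tr a+a^*).\label{trace}
\end{gather}

By a \emph{form} we mean a sum of products of factors $x^0$ and $\langle\bar x,\bar y\rangle$, each variable occurring once in each product. An operator $a$ that depends on some variables is identified with the form $va\cdot v'$, and an operator variable with a pair of variables $x\otimes y$. Given variables $x,y$, let $s$ interchange them, and let
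$$\gamma f=f(e_0,e_0)+f(e_+,e_-)+f(e_-,e_+)$$
be the contraction in $x,y$. For example $\gamma(\hat xb\hat y)=b^*+\tr b$, as one checks for $b=p\otimes q$.

The form
$$\kappa=\sum\langle\bar v_1,\bar v_4\rangle\langle\bar v_2,\bar v_5\rangle\langle\bar v_3,\bar v_6\rangle,$$
summed over the cyclic permutations of $v_4,v_5,v_6$, is nonzero on basis vectors exactly when three are $e_+$ and three are $e_-$. So it is symmetric and its contractions vanish. Call a form \emph{null} if it is a sum of forms having a factor $\kappa$. Null forms are preserved by products and contractions, and hence by substitutions. They vanish on basis vectors of which fewer than six lie in $V$. \emph{Except in Section 4, forms are taken modulo null forms.}

\begin{lemm}\label{forms}
(a) Multiplication by $\langle\bar x,\bar y\rangle$ or by $\det(x,y,w)$, for new variables $x,y,w$, is injective. So is the substitution of $[x,y]$ for a variable.\\
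(b) If $sf=f$ and $\gamma f=0$, then $f=\chi([x,y])$ for some form $\chi$.\\
(c) If a form $f(a)$ vanishes for $a=\hat x\hat y$, then $f(a)=\tr(a)f(1)$. If it also vanishes for $a=\hat x\hat y\hat w$, then $f=0$.
\end{lemm}
\pf We split forms into parts according to which variables lie in $V$.

(a) Suppose $\langle\bar x,\bar y\rangle f=0$. A part of $f$ with a variable in $V$ is recovered by contracting that variable with $x$. The remaining part is recovered by evaluation. The other statements follow on setting variables equal to $e_0$ or restricting them to $V$.

(b) Let $c$ be the part of $f$ with $x,y\in V$. Then $0=c+sc=\langle x,y\rangle\gamma c$, so $\gamma c=0$ and $f(e_0,e_0)=0$. It is thus enough to show that $c$ is divisible by $\langle x,y\rangle$. This is clear if no other variable is in $V$. If $w$ is one, the relation $\kappa=0$ says that $c(x,y,w)+c(y,w,x)+c(w,x,y)=0$. So $c(x,y,w)=c(w,y,x)+c(w,x,y)$, which is divisible by $\langle x,y\rangle$.

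(c) Use (\ref{basic}), the equality $\tr(\hat x\hat y\hat w)=\det(x,y,w)$ and part (a). \eop

Take the free associative algebra on infinitely many \emph{letters} $y_i$ and factor out the words with a repeated letter. A word $y_1\cdots y_k$ determines the form $v\hat y_1\cdots\hat y_k\cdot v'$. Let $A$ be the further quotient by the multilinear polynomials whose form is null, and $A_k$ the span of the words in $y_1,\ldots,y_k$ of length $k$. Let $\Gamma$ be the group generated by the elements $1+y_i$ of $A$. We treat elements of $A$ as operators, discarding terms in which a letter is repeated.

\begin{lemm}\label{cubic}
If $g\in\Gamma$ and $u=g+1$, then for every operator $b$
\begin{gather}
ubu=[b^*,\partial u]+\tr(u)\partial b+\tr(b)\partial u+\tr(b\partial u),\label{F2}\\
u^2bu=ubu^2=\tr(u)(b^*+\tr b).\label{F1}
\end{gather}
In particular $u^3=0$, and $\Gamma$ has exponent $4$.
\end{lemm}
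\pf Let $c$ permute the factors of $W^{\otimes3}$ cyclically, let $j:W^{\otimes3}\to W$ be the sum of the three contractions, and put $p=1+c+c^2+jj^*$. Grade $W^{\otimes3}$ by the parity of the number of factors from $V$. Then $p$ preserves parity. On tensors with one factor from $V$ we have $1+c+c^2=jj^*$. On $V^{\otimes3}$ we have $j=0$, and $1+c+c^2$ is the form $\kappa$. So $p$ vanishes on the odd part.

The action of the Lie algebra $W$ commutes with $p$. Here $e_0$ acts as the projection on the odd part, and $V$ reverses parity. Hence $W$ annihilates $p$, and $g^{\otimes3}p=p$.

Let $L(a)$ be the trace of $(1\otimes1\otimes a)p$ over the third factor. Write $(ik)=v_i\cdot v_k$ and $a_{ik}=v_ia\cdot v_k$. With input $v_1\otimes v_3$ and output $v_2\otimes v_4$, the twelve terms of $p$ give
$$L(a)=S(a)+a^*_{12}(34)+(12)a^*_{34}+\tr(a)\{(12)(34)+(13)(24)\},$$
where $S(a)=(13)(\partial a)_{24}+(24)(\partial a)_{13}+(23)(\partial a)_{14}+(14)(\partial a)_{23}$. As $g^{-1}=g^*$, we have $(g\otimes g)L(1)=L(g^*)$. This reads
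$$u_{12}u_{34}=S(u)+\tr(u)\{(12)(34)+(13)(24)\},$$
which is (\ref{F2}) for $b=v_2\otimes v_3$. Taking $b=1$ gives $u^2=\partial u$. Interchanging $v_3$ with $v_4$, or $v_1$ with $v_2$, and adding gives (\ref{F1}). \eop

Whenever all elements of a group of units satisfy $(g+1)^3=0$, the relation for $gh$ gives
\begin{equation}\label{ghg}
ghg+g=h^{-1}g^{-1}h^{-1}+h^{-1}.
\end{equation}
For letters $x,y$, let $C$ be the span of the words containing $xy$ or $yx$ as a subword. Taking $g=(1+x)(1+y)$ in (\ref{ghg}) shows that
\begin{equation}\label{adj}
xby+ybx\in C\quad\mbox{for all }b.
\end{equation}

Let $T_N$ be the space of forms in $N$ variables that are invariant under the Lie algebra $W$, so that $A_k\subseteq T_{k+2}$. Define $d_0=1$, $d_1=0$ and
$$d_N=2d_{N-1}+d_{N-2}\ \ (N\mbox{ even}),\qquad d_N=2d_{N-1}+d_{N-2}-1\ \ (N\mbox{ odd}).$$
Thus $d_2,\ldots,d_{11}$ are $1,1,3,6,15,35,85,204,493,1189$, and
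\begin{equation}\label{closed}
d_{2k+1}=\frac{(3+2\sqrt2)^k-(3-2\sqrt2)^k}{4\sqrt2}.
\end{equation}

We need two functionals. Let $\varphi_0(f)=f(e_0,\ldots,e_0)$. Let $f_{ij}$ be the value of $f$ when the variables $i,j$ are $e_+,e_-$ and the others are $e_0$, and put $\varphi(f)=\sum_{i<j}f_{ij}$. For a word $y_1\cdots y_k$ with $k\ge2$,
\begin{equation}\label{pairs}
f_{ij}=1\iff\mbox{one of $i,j$ is in $\{v,y_1\}$ and the other in $\{y_k,v'\}$.}
\end{equation}
So $\varphi_0$ and $\varphi$ vanish on $A_k$. For a nonempty word $b$ we have $\varphi_0(\tr b)=0$ and $\varphi(\tr(b)\hat y)=0$. If $b$ has length $k\ge3$, then $\varphi$ takes the value $k$ on the scalar operator $\tr b$, as the pairs that contribute are the cyclically adjacent letters.

\begin{lemm}\label{dims}
We have $\dim T_N=d_N$. For $k\ge2$, the space $A_k$ is a hyperplane of $T_{k+2}$, equal to the kernel of $\varphi_0$ if $k$ is even and of $\varphi$ if $k$ is odd. For even $N\ge2$, the space $T_N$ is spanned by products of dot products, and $(1+s)T_N=\{\chi([x,y]):\chi\in T_{N-1}\}$.
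\end{lemm}
\pf Clearly $T_0=\F$ and $T_1=0$. The map $\gamma$ sends $T_N$ to $T_{N-2}$. By Lemma \ref{forms}, the kernel and the image of $1+s$ on $\ker\gamma$ both consist of forms $\chi([x,y])$ with $\chi\in T_{N-1}$. For the image we also have $\varphi_0(\chi)=0$, a proper condition if $N$ is odd. Hence $\dim T_N\le d_N$.

Put $a_k=\dim A_k$, so that $a_1=1$ and $a_2=2$. For $k\ge3$, single out letters $x,y$, and let $C'\subseteq A_k$ be spanned by $C$ and the words containing $xy_1y$. Then $\gamma C=0$ and $\gamma C'=A_{k-2}$. By (\ref{F2}) we have $xy_1y+yy_1x=[[x,y],y_1]$. So $(1+s)C=(1+s)C'$ is the copy $C_0$ of $A_{k-1}$ obtained by substituting $[x,y]$. As $C_0\subseteq C$ is fixed by $s$, we get $a_k\ge2a_{k-1}+a_{k-2}$, and in particular $a_3\ge5$.

Let $b$ be the product of the other $k-2$ letters. If $k\ge5$ is odd, then $\varphi$ shows that $\gamma(xby)\notin A_{k-2}$, and we gain one dimension. If $k$ is even, then by (\ref{F2})
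\begin{equation}\label{chi}
xby+ybx=\chi([x,y]),\qquad\chi(n)=[b^*,\hat n]+\tr(b)\hat n+\tr(b\hat n),
\end{equation}
and $\varphi(\chi)=1$. So $xby+ybx$ is an $s$-fixed element of $C$ outside $C_0$, and $xby\notin C'$. We gain two dimensions.

By induction $a_k\ge d_{k+2}-1$. Since $\varphi_0$, respectively $\varphi$, is nonzero on $T_{k+2}$, all our inequalities are equalities. Finally, words of even length are sums of products of dot products by (\ref{basic}), and $\varphi_0=1$ on any such product. \eop

\section{The group algebra modulo $(g+1)^3$}

Let $B$ be the free group of exponent $4$ on $x_1,x_2,\ldots$, and let $\Lambda$ be the quotient of $\F B$ by the ideal generated by all $(g+1)^3$. Put $u_i=x_i+1$ and let $\Delta$ be the augmentation ideal. Extend $g^*=g^{-1}$ linearly and put $\partial a=a+a^*$, so that $\partial g=(g+1)^2$. The elements $c\,\partial g$ span an ideal $J$, and $\Lambda/J$ is the commutative algebra on the $u_i$ with $u_i^2=0$. For a variable $x$, let $I_x$ be the ideal generated by $x+1$.

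Let $\delta_i$ be the substitution $x_i\mapsto1$. For a group or space $X$ on which the $\delta_i$ act, the \emph{component} $X_k$ consists of the elements in the variables $x_1,\ldots,x_k$ that are killed by each of $\delta_1,\ldots,\delta_k$. As the $\delta_i$ are commuting retractions, taking components is exact and
\begin{equation}\label{comp}
\log|B(m,4)|=\sum_k\binom mk\log|B_k|.
\end{equation}

Summing (\ref{ghg}) over the four powers of $g=1+u$ gives
\begin{equation}\label{sand}
u^2bu=ubu^2,\qquad u^2bu^2=0\qquad(b\in\Lambda).
\end{equation}
If $h=1+n$ with $n\Lambda n=0$, for example $n=\partial g'$ with $g'\in B$, then (\ref{ghg}) becomes
\begin{equation}\label{skew}
gng=n+g^{-1}n+ng^{-1}.
\end{equation}
Equivalently $unu=[u^2,n]$, and it follows that
\begin{equation}\label{tn}
u^2nu=n+n^g+\partial(gn).
\end{equation}

Call an element of $\Lambda$ \emph{null} if it vanishes under every substitution of elements of $\Gamma$, and let $\bar\Lambda$ be the quotient by the null elements. Repeated use of (\ref{F2}) turns an element of $\Lambda_j$ into an invariant form that is linear in each of the operators $u_1,\ldots,u_j$. By Lemma \ref{forms}(c), this embeds $\bar\Lambda_j$ in $T_{2j+2}$. By Lemma \ref{cubic}, $\bar\Lambda$ is closed under the operations
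\begin{equation}\label{tz}
t_a(b)=\tr(a)(b^*+\tr b),\qquad z(a,b)=\tr(b\,\partial a)\qquad(a\in\Delta).
\end{equation}
Let $Z$ be the span of the scalars $z(a,b)$.

\begin{lemm}\label{image}
For $j\ge1$, the two scalars $\tr(u_1\cdots u_j)$ and $\tr(u_1)\cdots\tr(u_j)$ span $T_{2j}$ modulo $Z_j$, and $T_{2j+2}$ modulo $\bar\Lambda_j$. The space $\partial\bar\Lambda_j$ has dimension $d_{2j+1}$ and consists of all self-adjoint elements of trace zero in $T_{2j+2}$.
\end{lemm}
\pf By Lemma \ref{dims}, $T_{2j+2}$ is spanned by the products $\tr(w_1)\cdots\tr(w_r)w_0$, where the $w_i$ are words in the $u_i$ and $u_i^*$. Using $t$, each of these is congruent modulo $\bar\Lambda$ to a scalar. The space $Z$ contains $\tr J$ and is closed under multiplication by $\tr a$, since $\partial t_a(b)=\tr(a)\partial b$. As $t_a(b)\in J$, it contains
\begin{equation}\label{trtr}
\tr(t_a(b^*)c)=\tr(a)\tr(bc)+\tr(a)\tr(b)\tr(c).
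\end{equation}
This proves the first statement. Hence $\partial\bar\Lambda_j=\partial T_{2j+2}$, and the second follows from Lemmas \ref{forms}(b) and \ref{dims}. \eop

Let $\mathfrak a$ be the ideal generated by all values of the null elements in at most three variables, and put $\Lambda'=\Lambda/\mathfrak a$. In $\Lambda'$ we may define bilinear operations $t,z$ by setting, for $u=g+1$ and $b\in\Delta$,
$$t_u(b)=u^2bu,\qquad z(u,b)=ubu+[b^*,\partial u]+t_u(\partial b)+t_b(\partial u),$$
with $t_u(1)=z(u,1)=0$. Every identity in three variables that follows from (\ref{tz}) holds in $\Lambda'$. Thus $z$ is symmetric and has central values, $t_a$ commutes with conjugation, $t_{ab}=t_{ba}$ and $t_{t_a(b)}=0$. Moreover, for $a,b,c\in\Delta$,
\begin{gather}
z(a,c\,\partial b)=z(b,\partial a\,c),\qquad z(a,b)\partial c=t_{b\partial a}(\partial c),\label{i1}\\
z(a,b)c=t_{b\partial a}(c^*)+z(a,t_c(b)),\label{i2}\\
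t_a(b)c=b^*t_a(c^*)+t_b(t_a(c))+t_a(t_c(b^*)),\label{i3}\\
t_a([b,c])=[t_a(b),c^*],\qquad t_a(b\,\partial c)=t_a(\partial c)b^*+z(b,t_a(c)).\label{i4}
\end{gather}

We make a variable $x=1+y$ into a \emph{letter} $y$ by factoring out $I_x^2$. Then $y^*=y$, $t_y=0$ and $z(y,\cdot)=0$, and (\ref{skew}) holds for $n=y$. Write $\Lambda(j,k)$ for the component with $j$ ordinary variables and $k$ letters, and similarly for quotients of $\Lambda$. It maps to $T_N$, where $N=2j+k+2$.

One further null element is needed. Let $b=u_1u_2u_3+u_2u_3u_1+u_3u_1u_2$. The relation $(x_1x_2x_3+1)^3=0$ shows that $\partial b\in I_{x_1}^2+I_{x_2}^2+I_{x_3}^2$. Since $ucu=u\,\partial(cu)+\partial u\,c^*$, we can write $\partial b=\sum c_i\,\partial a_i\,c_i'$, where in each term either $a_i$ is some $u_r$, or $a_i$ and $c_i$ lie in the same $I_{x_r}$. Put
$$\xi(u_1,u_2,u_3,u_4)=z(b,u_4)+\sum z(a_i,c_i'u_4c_i)\in\Lambda'.$$
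This is null by (\ref{tz}), and it reduces to $z(b,u_4)$ when $u_1,u_2,u_3$ are letters. By (\ref{i1}) and conjugation we have $z(a,c\,\partial h\,c')=z(h,c'\,\partial a\,c)$. Together with the second identity in (\ref{i1}), this gives
\begin{equation}\label{xiJ}
\xi(u_1,u_2,u_3,J)=0,\qquad\xi J=J\xi=0.
\end{equation}
Let $\mathfrak b$ be the ideal of $\Lambda'$ generated by the values of $\xi$, and $\Lambda''=\Lambda'/\mathfrak b$. Our aim is to prove that $\Lambda''=\bar\Lambda$. The next two lemmas hold in both $\Lambda'$ and $\Lambda''$.

\begin{lemm}\label{layers}
Let $x=1+u$ be an ordinary variable, $I=I_x$, and $R$ the subalgebra generated by the other variables.\\
(a) $I^2=R\,\partial u\,R+z(u,R)+I^3$, and $z(u,J\cap R)\subseteq R\,\partial u\,R$.\\
(b) $I^3=R\,t_u(R)\,R$ and $I^4=0$.\\
(c) Let $n$ be a letter and $Q=R\,t_u(n)\,R$. The part of $I^3$ involving $n$ is spanned modulo $Q$ by the elements $t_u(nb)$ with $b$ not involving $n$, and these lie in $Q$ when $b\in J$.
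\end{lemm}
\pf (a) The subalgebra generated by $R$ and $x^2$ is $R\oplus R\,\partial u\,R$. So $t$ and $z$ take values in $R\,\partial u\,R$ when one argument lies there and the other in $R$. Now (\ref{i1}) gives the second statement, and then (\ref{i2}) gives $z(u,b)c\in R\,\partial u\,R$ for $c\in\Delta\cap R$. The first statement follows from the definition of $z$.

(b) The element $t_u(b)cu$ is null, hence zero. Express $ubu$ in $ubucu$ through $z(u,b)$, and use $z(u,b)cu=c\,z(u,b)u$. This shows that $ubucu\in R\,t_u(R)\,R$, and both claims follow.

(c) Identity (\ref{i3}), with $c$ a conjugate of $n$, and its adjoint show that $a\,t_u(b)\,a'\in Q$ whenever $n$ occurs in $a$ or $a'$. By (\ref{i4}), then, $t_u(anb)\equiv t_u(nba)$ and $t_u(nb\,\partial c)\equiv0$ modulo $Q$. Finally let $b$ involve $n$, and let $c\in\Delta$ not involve $n$. By (\ref{i3}), $t_u(b)c\equiv t_u(t_c(b^*))$. This lies in $Q$, as $t_c(b^*)$ is a sum of terms $\partial g\,b^*(g+1)$. The same holds for $c\,t_u(b)$. \eop

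In particular every element of $I$ is a linear function of $u$, so we may substitute any element of $\Delta$ for $u$.

\begin{lemm}\label{two}
If all variables are letters, the component on $x,y,y_1,\ldots,y_r$, where $r\ge1$, is spanned modulo $C$ by $xy_1\cdots y_ry$ and the words containing $xy_1y$.
\end{lemm}
\pf Work modulo $C$ and put $M(b)=xby$, which equals $ybx$ by (\ref{adj}). Let $g,h$ be group elements in the other letters. Multiply (\ref{skew}), with $n=y$, on the left by $xc$. Also apply (\ref{skew}) to $n=y$ and the group element $g(1+x)h$. We get
\begin{gather}
M(cg)g+M(cg^{-1})=M(c)(1+g^{-1}),\label{E1}\\
gM(h)gh+ghM(g)h=M(h^{-1})g^{-1}+h^{-1}M(g^{-1}).\label{E2}
\end{gather}
In particular $M(g^{-1})=M(g)g$. Let $Q$ be the bimodule generated by the $M(y_i)$. For letters $n,n'$, taking $g=1+n$ and $h=1+n'$ in (\ref{E2}) gives $nM(n')=M(n)n'$. So the component of $Q$ is spanned by the words containing $xy_1y$. Taking just one of $g,h$ equal to $1+n$ gives
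$$nM(h)h+M(h)[n,h]\in Q,\qquad gM(g)n+gnM(g)+nM(g)g\in Q.$$
By induction on the length of a word $b$, these show that $nM(b)$ and $M(b)n$ lie in $Q$. Now (\ref{E1}) gives $M(J)\subseteq Q$, so modulo $Q$ the order of the letters in $b$ is immaterial. \eop

\begin{prop}\label{present}
We have $\Lambda''=\bar\Lambda$, and $\dim\bar\Lambda_j=d_{2j+2}-2$ for $j\ge2$. Also $\Lambda''(0,k)=A_k$ for all $k$.
\end{prop}
\pf We work in $\Lambda''$, with the notation of Lemma \ref{layers}. Let
$$\sigma:\Lambda''(j-1,k+1)\to\Lambda''(j,k),\qquad\tau:\Lambda''(j-1,k)\to\Lambda''(j,k)$$
replace a letter $n$ by $\partial u$ and by $t_u(n)$ respectively. The first is induced by the substitution $1+n\mapsto x^2$. The second is a sum of maps induced by substitutions, by (\ref{tn}). So both are well defined. Let $b$ be the product of all the $u_i$ and letters other than $u$. The space $\Lambda''(j,k)$ has three layers:
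\begin{itemize}
\item $I/I^2$, which is $\Lambda''(j-1,k+1)$;
\item $I^2/I^3$, spanned by the image of $\sigma$ and $z(u,b)$;
\item $I^3$, spanned when $k\ge1$ by the image of $\tau$ and $t_u(b)$.
\end{itemize}
Let $H(k)$ be the statement that $z(u,y_1\cdots y_k)\in R\,\partial u\,R+I^3$ for letters $y_i$.

\medskip\noindent\emph{Step 1: letters only.} Put $p_k=\dim\Lambda''(0,k)$. Then $p_2=2$ and $p_3=5$. We claim that $p_k\le2p_{k-1}+p_{k-2}+2$ for $k\ge4$, and that the final $2$ can be replaced by $1$ if $H(k-2)$ holds.

If $\sum a_ina_i'=0$ for a letter $n$, then $\sum a_iua_i'\in I^2$. So this sum is a combination of terms of the kinds $a\,\partial u\,a'$, $z(u,b)$ and $a\,t_u(c)\,a'$.

First put $u=xy$. Then $\partial u=[x,y]$ and $t_u=0$. So the component of $C$, modulo $z(xy,b)$ and the words containing $[x,y]$, is an image of $\Lambda''(0,k-1)$. It therefore has dimension at most $2p_{k-1}+1$, and at most $2p_{k-1}$ under $H(k-2)$.

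Next put $u=xny+nyx+yxn$. Then $\partial u=0$, and $z(u,\cdot)=0$ because $\xi=0$. Also $t_u(c)=[x,y]cn+[x,n]cy+[y,n]cx\in C$ by (\ref{adj}). So the words containing $xny$ span, modulo $C$, an image of $\Lambda''(0,k-2)$. The claim follows from Lemma \ref{two}.

\medskip\noindent\emph{Step 2: $H(k)$ for odd $k$.} This is clear for $k=1$, and for $k=3$ it follows from $\xi=0$. Suppose it is known up to an odd $k\ge3$. By Step 1 and Lemma \ref{dims}, $\Lambda''(0,i)=A_i$ for $i\le k+3$.

For odd $i\le k$, the layers of $\Lambda''(1,i)$ then have dimensions at most $d_{i+3}-1$, $d_{i+3}-1$ and $d_{i+2}$. These dimensions are attained in $T_{i+4}$. The first two are detected by putting $u=\hat x$ and $u=\hat x\hat y$, and $I^3$ maps onto $\tr(u)T_{i+2}$. So $\Lambda''(1,i)$ embeds in $T_{i+4}$.

For new letters $y,y'$ define
$$P(a)=yay'+[[a,y],y']+[y,y']a+t_a(y)y'=ayy'+yy'a+y'ay+t_a(y)y'.$$
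As forms, $\partial P(a)=(y\cdot y')\partial a$. Indeed for $a=p\otimes q$ this says that
$$[[y,p],[q,y']]+[[[p,q],y],y']+[[[y,y'],p],q]+(p\cdot q)[y,y']=(y\cdot y')[p,q],$$
which follows from the formula for a double bracket. Hence the element $f(a,u)=z(P(a),u)+z(a,P(u))$ of $\Lambda''(2,2)$ has form zero.

As $\Lambda''(1,3)$ embeds in $T_7$, we have $f\in I^2$, say $f\equiv\sigma f_1+\epsilon z(u,ayy')$ modulo $I^3$. Replace both $u$ and $a$ by products of two letters. Then $f_1+\epsilon\tr(ayy'\hat n)=0$, and applying $\varphi$ gives $\epsilon=0$. So $f\in R\,\partial u\,R+I^3$.

Starting from a letter and applying $P$ repeatedly, we obtain $b_k\equiv y_1\cdots y_k$ modulo $J$ such that the form $\partial b_k$ is zero. Then $z(b_k,\cdot)=0$, since $\Lambda''(1,k)$ embeds in $T_{k+4}$. Thus $z(P(b_k),u)=f(b_k,u)$, which proves $H(k+2)$.

\medskip\noindent\emph{Step 3: $j,k\ge1$.} For even $k\ge2$, Lemma \ref{dims} provides $f\in A_k$ equal to $b^*+\tr b$, where $b=y_1\cdots y_k$. Let $\tau$ act on $y_1$, and put
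$$q_{1,k}=t_u(b)+\tau f\in\Lambda''(1,k),\qquad q_{j,k}=\tau q_{j-1,k}\in\Lambda''(j,k).$$
These elements have form zero. Let $\sigma$ act on $y_2$. By Lemma \ref{layers}(c), $\sigma q_{1,k}=\tau f'$ for some $f'\in\Lambda''(1,k-1)$. The form of $f'$ is zero, so $f'=0$ by Step 2. Hence $\sigma q_{j,k}=0$ for all $j$.

We claim that $\dim\Lambda''(j,k)\le d_N-1$, and that for even $k$ the quotient by $\F q_{j,k}$ has dimension at most $d_N-2$. Use induction on $j$. The three layers have dimensions at most $d_{N-1}-1$, $d_{N-1}$ and $d_{N-2}$. If $k$ is odd, the second bound drops by one, by $H(k)$ when $j=1$ and by $\sigma q_{j-1,k+1}=0$ when $j>1$. If $k$ is even, the third drops by one modulo $q_{j,k}$. The claim follows from the recursion for $d_N$.

\medskip\noindent\emph{Step 4: $k=0$ and $j\ge2$.} The first two layers have total dimension at most $2d_{N-1}-1$. Let $\pi:\Lambda''(j-1,2)\to I^3$ replace the letters $y_1,y_2$ by $\partial u,u$. It is well defined because $I^4=0$, and it is onto the third layer. It kills the space $C$ formed with $y_1,y_2$. By (\ref{F1}), the form of $\pi f$ is $\tr(u)\gamma f$.

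We check that $\pi q_{j-1,2}=0$. Write $q_{1,2}=q(y_1,y_2)$. By (\ref{tn}), $\pi q_{j-1,2}=q(\partial c,u)$, where $c$ is a sum of conjugates $u^g$ and an element of $R\,\partial u\,R$. The element $q(\partial u^g,u)$ is a value of a null element in three variables, so it is zero. The relation $\sigma q_{1,2}=0$ holds for either letter, by the symmetry of Lemma \ref{layers}(c) and since $t_u(y_1)y_2=y_1t_u(y_2)$ by (\ref{i3}). It says that $q(\partial h,u)\in I^2$ for a new variable $h$. Substituting $g(x^2)^{g'}$ and $g$ for $h$ and adding, we get $q(\partial c,u)\in I^4=0$ for $c\in R\,\partial u\,R$.

Put $u_j=\hat n$ in Lemma \ref{image}. With Lemma \ref{dims}, this shows that $T_{N-1}$ is spanned by the image of $\Lambda''(j-1,1)$ and the form $\chi$ of (\ref{chi}). So, on the image of $C$ in $T_N$, the map $1+s$ has rank at least $d_{N-1}-1$ and nullity at least $d_{N-1}$. The third layer thus has dimension at most
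$$(d_N-2)-(2d_{N-1}-1)=d_{N-2}-1.$$
Altogether $\dim\Lambda''_j\le d_N-2$, while $\dim\bar\Lambda_j\ge d_N-2$ by Lemma \ref{image}. For $j=1$ the elements $u,u^2$ span $\Lambda_1$ and are independent in $\bar\Lambda$. \eop

\section{Detecting null elements}

In this section forms are not reduced modulo null forms. Let $\Psi_n(y_1,\ldots,y_n)$ be the multilinear part of degree $n$ of $(g+1)^3$, where $g=(1+y_1)\cdots(1+y_n)$. Then $\Lambda(0,n)$ is the space of multilinear polynomials modulo the products $a\Psi_rb$, with the letters in any order. Interchanging adjacent arguments $y,y'$ changes $\Psi_n$ by $\Psi_{n-1}(\ldots,[y,y'],\ldots)$.

Let $f$ be a null multilinear polynomial and $S$ a set of six of the variables $v,v',y_i$. Let $\kappa_S(f)$ be the value of $f$ when three members of $S$ are $e_+$, three are $e_-$, and the other variables are $e_0$. Put
$$\theta(f)=\sum_S\kappa_S(f),\qquad\theta'(f)=\sum_{S\ni v,v'}\kappa_S(f).$$
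When a bracket is substituted for a variable, each set $S$ containing that variable gives two new sets, and the other sets give none. Hence $\theta(\Psi_n)$ and $\theta'(\Psi_n)$ do not depend on the order of the arguments, and
$$\theta(yf)=\theta(fy)=0,\qquad\theta'(yf)=\theta'(fy)=\theta'(f).$$

\begin{lemm}\label{theta}
We have $\theta'(\Psi_n)=n+\binom n2$ for $n\ge3$, and $\theta(\Psi_5)=1$.
\end{lemm}
\pf The matrix $g$ is orthogonal of determinant $1$, so the Cayley--Hamilton theorem gives $(g+1)^3=(\tr g+1)(g^2+g)$. Let $n\ge4$, the case $n=3$ being trivial. Take $v=v'=e_-$, give four chosen letters the values $e_-,e_+,e_+,e_+$ in this order, and give the rest the value $e_0$.

Let $t$ be the formal commutative product of the factors $1+y$ over the unchosen letters, and $t_i$ the product over those preceding the $i$th chosen letter. The coefficient of the chosen letters $1,i$ in $\tr g$ is $(1+t)t_1t_i$. The coefficient of the remaining two, $j$ and $l$, is $tt_jt_l$ in $vg\cdot v'$ and zero in $vg^2\cdot v'$. Summing over $i=2,3,4$ gives $(1+t)t_1t_2t_3t_4$.

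We need the coefficient of the product of all unchosen letters. The chosen letters leave five gaps. The term $t_1t_2t_3t_4$ contributes when all unchosen letters are in the second and fourth gaps, and the other term when none is. So
$$\theta'(\Psi_n)=(n-3)+\binom{n-2}2=n+\binom n2\quad\mbox{in }\F.$$

For $n=5$ there are two more sets $S$, omitting $v$ and $v'$ respectively. Their contributions do not depend on the order of the arguments and are interchanged by reversing it. So $\theta(\Psi_5)=\theta'(\Psi_5)=1$. \eop

\begin{lemm}\label{lambda}
There is a bimodule homomorphism $\lambda$ from the ideal of null elements of $\Lambda$ to $\Lambda/J$, commuting with the $\delta_i$, with the following property. If a null element is a sum of words in the $u_i$, each with a repeated variable, then $\lambda$ is the coefficient of $\varepsilon$ in its image in the commutative algebra with $u_i^2=\varepsilon u_i$ and $\varepsilon^2=0$.
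\end{lemm}
\pf Represent a null element by a polynomial in the $u_i$. Its multilinear components are null. On words with a repeated variable define $\lambda$ as stated. On a null multilinear polynomial $f$, let $\lambda(f)$ be the product of its variables times $\theta'(f)+\operatorname{inv}(f)$, where $\operatorname{inv}$ is the linear extension of the number of inversions of a word. The coefficients of $f$ sum to zero, by evaluation at $v=e_+$, $v'=e_-$, $y_i=e_0$. So $\operatorname{inv}(afb)=\operatorname{inv}(f)$, and $\lambda$ is a bimodule homomorphism on these polynomials.

It remains to see that $\lambda((g+1)^3)=0$ for every product $g$ of generators. Let $g_n$ be the part of $g$ of degree $n$ in $\Lambda/J$, so that $g_1g_{n-1}=ng_n$. In the algebra of the statement $g^2=1+\varepsilon g_1$. Thus the words with a repeated variable contribute $(1+g)g_1=\sum_{n\ge3}ng_n$.

In the algebra with $y_i^2=0$ and $y_jy_i=(1+\varepsilon)y_iy_j$, the square of $\prod(1+y_i)$ is $1+\varepsilon\sum_{i<j}y_iy_j$. Hence $\operatorname{inv}(\Psi_n)=\binom n2$ for $n\ge3$. By Lemma \ref{theta}, the multilinear words also contribute $\sum_{n\ge3}ng_n$, and the two contributions cancel. \eop

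\begin{lemm}\label{odd}
For odd $n\ge5$ the map $\Lambda(0,n)\to A_n$ is not injective.
\end{lemm}
\pf Order the letters, and let $\beta$ be the functional that is $1$ on a word exactly when its first letter is smaller than its last. By (\ref{pairs}), a null polynomial has an even number of words with a given first letter, with a given last letter, or with a given unordered pair of end letters. It follows that $\beta(a\Psi_rb)=0$ when $a$ or $b$ is a nonempty word, and that $\beta$ vanishes on $\Psi_{n-1}(\ldots,[y,y'],\ldots)$. So $(\beta,\theta)$ maps the relations of $\Lambda(0,n)$ into a line of $\F^2$. We show that it maps the null polynomials onto $\F^2$.

By (\ref{basic}), a word of length $4$ is a sum of an even number of the $15$ products of dot products in six variables. As $\dim A_4=14$, the words span all such sums. So the form $(y\cdot y')\hat y_1\hat y_2$ is exactly that of a polynomial. By (\ref{pairs}), $y_1$ is the only letter that begins an odd number of its words.

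Applying this to the first two letters of each word, we can multiply the form of any polynomial of degree at least $3$ by $y\cdot y'$ without changing $\beta$ or $\theta$. Now $(\beta,\theta)=(1,0)$ on $\Psi_3$, while $\theta(\Psi_5)=1$. The result follows. \eop

\section{The order of $B(m,4)$}

Let $K\le B$ be the group of laws of $\Gamma$, and $L$ the verbal subgroup generated by the laws in at most three variables. Let $D:B\to\bigoplus dx_i\,\Lambda$ be the Fox derivative, given by $D(x_i)=dx_i$ and $D(gh)=D(g)h+D(h)$.

For a new letter $y$, replacing $x_i$ by $x_i(1+y)$ multiplies the value of a word in $\Gamma$ by $1+\widehat{yc}$, where $c$ is the coefficient of $dx_i$ in its derivative. So the derivative of an element of $K$ has null coefficients. As $K$ lies in the Frattini subgroup, $\lambda D$ is a homomorphism on $K$.

In $B(k,4)$ put $x=x_k=1+u$ and $G=\langle x_1,\ldots,x_{k-1}\rangle$. Let $N$ be the normal closure of $x$ and $M$ the Frattini subgroup of $N$. Since $(gn)^4=1$ for $n\in N$, the group $N/M$ is a cyclic module for the image of $\F G$ in $\Lambda$. It is free, as one sees by taking the coefficient of $dx$ in $D$ and putting $x=1$. Write
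$$\mu(a)=[x^a,x],\qquad\nu(a,x)=[(x^2)^a,x].$$

\begin{lemm}\label{count}
For $k\ge2$ we have
$$\log|B_k|=\dim\Lambda_{k-1}+d_{2k}+d_{2k-1}+\log|(K\cap M)_k|.$$
\end{lemm}
\pf The map $w\mapsto w+1$ embeds $M/(K\cap M)$ in the additive group of the ideal $I_x^2$ of $\bar\Lambda$. Evaluate $w+1$ at $u=\hat y\hat y'$. This kills $[M,N]$, modulo which $M$ is generated by the $G$-conjugates of $x^2$ and the $\mu(a)$. By (\ref{trace}), the value is $\hat n$ with $n=[y,y']\rho(w)$, where $\rho$ is a $G$-homomorphism with
$$\rho(x^2)=1,\qquad\rho(\mu(a))=\tr a+a^*.$$
The image of $\rho$ contains $\bar\Lambda$ and all $\tr(a)b$, hence all $\tr(a)\tr(b)$. By Lemma \ref{image} and (\ref{trtr}), its component is $T_{2k}$.

If $\rho(w)=0$, then $w+1=\tr(u)f$ for some $f$, by Lemma \ref{forms}(c). We have $\partial w=(w+1)^2=0$, and (\ref{F1}) applied to $w$ gives $\tr(w+1)=0$. So $f\in\partial\bar\Lambda$ by Lemma \ref{image}. Conversely, put $n=(u^2)^a$. By (\ref{tn}) and (\ref{F1}), in $\bar\Lambda$ we have
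\begin{equation}\label{nu}
\nu(a,x)+1=n+n^x=un+nu=\tr(u)\tr(a)\partial a=\tr(u)\partial a,
\end{equation}
the last step holding because $t_{a+1}(\partial a)=0$. So the kernel of $\rho$ is generated modulo $K$ by the $\nu(a,x)$, and its component has dimension $d_{2k-1}$. \eop

By (\ref{nu}), the word
$$Y(x,a,h)=\nu(a,x)^{-1}\nu(a,x^h)$$
is a law of $\Gamma$. We compute its derivative. With $n=(u^2)^a$ as above,
$$D(\nu(a,x))=D(x)\alpha+D(a)nu,\qquad\alpha=uau+(ua+1)n^x.$$
By (\ref{sand}) and (\ref{skew}), $u\alpha=u^2au+un=u(a+1)u^2(a+1)^2$. Also $D(x^h)=D(x)h+D(h)u^h$. Therefore
$$D(Y)=D(x)\zeta+D(a)\eta+D(h)\eta',$$
where $\zeta=\alpha(x,a)Y+h\,\alpha(x^h,a)\in I_x^2$, the element $\eta\in I_x^3$ vanishes for $a=1$, and $\eta'\in I_a^3$. All three are null, and $\zeta\in\Lambda_3$.

If the variables commute, then $\alpha=u^2(a+1)$. So when $x$ is a generator and $a,h$ are words in the other generators, Lemma \ref{lambda} gives
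\begin{equation}\label{zeta}
\lambda(\zeta(x,a,h))=(x+1)(a+1)(h+1).
\end{equation}

\begin{lemm}\label{lower}
For $k\ge4$ the image of $(L\cap M)_k$ under $\lambda D$ contains the $2k-2$ independent elements
$$dx_i\,u_1\cdots u_k\ \ (1\le i\le k),\qquad dx_1\prod_{r\ne1}u_r+dx_i\prod_{r\ne i}u_r\ \ (1<i<k).$$
\end{lemm}
\pf Consider $Y(x_i,x_k,h)$ for $i<k$, then $Y(x_k,x_1,h)$, and then $Y(x_1x_i,x_k,h)$ for $1<i<k$. In each case $h$ is the product of the remaining generators. These elements lie in $N$, and their coefficient of $dx_k$ vanishes for $x_k=1$. So they lie in $L\cap M$.

Recall that $\lambda$ kills the null elements of each $I_{x_r}^3$. By (\ref{zeta}), the components of the images of the first $k$ elements are the $dx_i\,u_1\cdots u_k$. To compute modulo these, put $x_r=1$ in the coefficient of $dx_r$ for each $r$. By (\ref{zeta}) again, the other $k-2$ elements give the second family. \eop

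This is the point at which we use the known orders. By (\ref{known}) and (\ref{comp}),
\begin{equation}\label{small}
\log|B_k|=2,\ 8,\ 39,\ 210,\ 1198\quad\mbox{for }k=1,2,3,4,5.
\end{equation}

\begin{prop}\label{ring}
(a) For $k=4,5$, the map $\lambda D$ is injective on $(K\cap M)_k$, and $(K\cap M)_k\le L$.\\
(b) For $j\ge3$, the space $\mathfrak a_j$ has dimension $1$ and $\lambda$ is injective on it.\\
(c) For $j\ge4$ we have $\dim\Lambda_j=d_{2j+2}$.
\end{prop}
\pf As $\zeta\ne0$, we have $\dim\Lambda_3\ge83+1$. Lemmas \ref{count} and \ref{lower} give
$$\log|B_4|\ge84+85+35+6=210.$$
So equality holds, which proves (a) for $k=4$. Moreover $\zeta$ is the only nonzero null element of $\Lambda_3$. It is therefore symmetric, and it vanishes when any argument is a letter.

If $f\in\Lambda_2$ is null, then $fu_3$, $u_3f$ and the components in $\Lambda_3$ of $f(x_1x_3,x_2)$ and $f(x_1,x_2x_3)$ are multiples of $\zeta$. So for $j\ge3$ the space $\mathfrak a_j$ lies in the ideal generated by the values of $\zeta$. When at most five letters are shared among three arguments, one argument receives at most one. Hence $\Lambda'(0,5)=\Lambda(0,5)$. By Lemma \ref{odd} and Proposition \ref{present}, $\xi\ne0$ in $\Lambda'$. Also $\zeta u_4\ne0$ by (\ref{zeta}). Thus $\dim\Lambda_4\ge491+2$ and
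$$\log|B_5|\ge493+493+204+8=1198.$$
Again equality holds. This proves (a), and shows that $\mathfrak a_4=\F\zeta u_4$ and $\mathfrak b_4=\F\xi$. In particular $\xi$ is symmetric.

Identities in $\mathfrak a_3$ and $\mathfrak a_4$ can now be checked with $\lambda$. We find that $\zeta$ is central and killed by $J$, and that
\begin{gather*}
\zeta(x,ab,h)=\zeta(x,a,h)b+\zeta(x,b,h),\\
\zeta(x,a,h)(b+1)=\zeta(x,b,h)(a+1),\qquad\zeta(x,a,h)(a+1)=0.
\end{gather*}
So $\mathfrak a_j$ is spanned by $\zeta u_4\cdots u_j$, and (b) follows from (\ref{zeta}). We also see that $\Lambda'(0,n)=\Lambda(0,n)$ for all $n$.

For (c) we must show that $\dim\mathfrak b_j=1$ for $j\ge5$. By (\ref{xiJ}) and symmetry, $\xi$ vanishes when any argument lies in $J$. So the maps $\sigma,\tau,\pi$, taken in $\Lambda'$, kill $\mathfrak b$, as each replaces a letter by an element of $J$. Consequently the bounds for the second and third layers in the proof of Proposition \ref{present} remain valid in $\Lambda'$, except where $H(k)$ was used. For $j+k=5$ it was not used. Adding up the layers gives $\dim\mathfrak b_5\le\dim\mathfrak b(0,5)$, so the surjection $\mathfrak b_5\to\mathfrak b(0,5)$ is bijective.

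In Step 1 of that proof, the words containing $xny$ trivially span at most $(k-2)!$ dimensions. This gives $\dim\Lambda'(0,4)\le14$ and $\dim\Lambda'(0,5)\le36$, while $\dim A_4=14$ and $\dim A_5=34$. Hence $\mathfrak b(0,4)=0$, so $\xi u_5=0$, and $\dim\mathfrak b_5\le2$. The alternating group of degree $5$ must then act trivially on $\mathfrak b_5$, and so $\xi(u_1u_2,u_3,u_4,u_5)$ is symmetric in all five variables.

It follows that $\mathfrak b_j$ is spanned by $\xi_j=\xi(u_1,u_2,u_3,u_4\cdots u_j)$. By Lemma \ref{odd}, $\xi_n\ne0$ for odd $n\ge5$. Since $\xi_{j+1}$ is a value of $\xi_j$, every $\xi_j$ is nonzero. \eop

\begin{lemm}\label{upperL}
For $k\ge5$ we have $\log|(L\cap M)_k|=2k-2$.
\end{lemm}
\pf The derivatives of elements of $L$ have coefficients in $\mathfrak a$. If $w$ lies in $L_4$ or $L_5$ and $\lambda D(w)=0$, then $D(w)=0$ by Proposition \ref{ring}(b). So $w\in M$, and $w=1$ by part (a). Thus $\lambda D$ is injective on $L_4$ and $L_5$. By Lemma \ref{lower} there is $U\in L_4$ with
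$$\lambda D(U)=(dx_1\,u_2+dx_2\,u_1)u_3u_4.$$
The group $K_4/(K\cap M)_4$ embeds in $\F\zeta$, so $\log|K_4|\le7$. The images of $U$ and $[U,x_1]$ under permutations of the variables generate a group of order at least $2^7$. Hence $K_4$ lies in the verbal subgroup $L'$ generated by $U$.

We first show that $L_k=L'_k$ for $k\ge4$. The group $L$ is generated by the values of the words in $K_2$ and $K_3$. It is abelian modulo $L'$, since the commutator of two words of $K_2$ in disjoint variables lies in $K_4$, as does $[K_3,x_4]$. Consider a value whose arguments are products of generators, of total length at least $4$. Cut the arguments into four nonempty factors in all, and regard these as new variables. The component in these four variables is trivial modulo $L'$, and this expresses the value through shorter ones. So $L/L'$ is generated by elements involving at most three generators, as required.

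Next, $U=1$ in $\Lambda$, because $U+1$ is obtained from $D(U)$ by replacing $dx_i$ with $u_i$. Using $\lambda D$ on $L_4$ and $L_5$, we find that $U^2=1$ and that $U$ commutes with squares. So $L'$ is a $\Lambda/J$-module, which we write additively. In the same way, $U$ is symmetric in its first two arguments and in its last two, it satisfies $U(gg')=U(g)g'+U(g')$ in each argument, and
\begin{gather*}
U(a,b,c,d)(e+1)=U(a,b,e,d)(c+1),\qquad U(a,b,c,d)(c+1)=0,\\
U(a,b,c,d)(e+1)+U(b,e,c,d)(a+1)+U(e,a,c,d)(b+1)=0.
\end{gather*}

Thus $L'_k$ is spanned by elements $[i,j;c]=U(x_i,x_j,x_r,x_s)c'$, which depend only on $\{i,j\}$ and the squarefree monomial $c=u_ru_sc'$. The last relation gives $[i,i;c]=0$ and $[i,j;u_iu_lc]=[i,l;u_iu_jc]$. So $[i,j;c]$ vanishes if both $u_i$ and $u_j$ divide $c$, and depends only on $i$ if just $u_i$ does. If neither does, the same relation reduces us to $i=1$. Hence $\log|L_k|\le k+(k-1)$.

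Permuting the variables in Lemma \ref{lower} shows that $L_k$ is not contained in $M$. So $\log|(L\cap M)_k|\le2k-2$, and Lemma \ref{lower} gives equality. \eop

\begin{lemm}\label{upperK}
For $k\ge5$ we have $(K\cap M)_k\le L$.
\end{lemm}
\pf Work modulo $L$, and let $H$ be generated by the $\nu(a,x)$ with $a\in G$. By the proof of Lemma \ref{count} and Proposition \ref{ring}(a), a word of $M$ in $x$ and at most four other variables lies in $H$ if $\rho$ vanishes on it. This remains true when elements of $G$ are substituted for the other variables.

By (\ref{nu}) and the laws of $\Gamma$ in three variables, $H$ is normal, elementary abelian and central in $N$. The previous paragraph shows that $[M,N]M^2\le H$. So $M/H$ is a module generated by $w=x^2$ and the $\mu(a)$. Both $\mu$ and $\nu(c,x)=[w^c,x]$ extend to linear maps on the image of $\F G$ in $\Lambda$, with values in $M/H$ and $H$ respectively.

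By Proposition \ref{present}, the null ideal is generated by values of null elements in four variables. So it annihilates $w$, and the submodule generated by $w$ is an image of $\bar\Lambda$. Modulo this submodule we have, for $a,b,c\in\Delta$,
$$\mu(J)\equiv0,\qquad\mu(a)b\equiv\mu(b)a,\qquad\mu(a)bc\equiv\mu(ab)c.$$
Indeed, by (\ref{tz}) and (\ref{trtr}), $\rho$ sends each difference into $\bar\Lambda$. So the component of the quotient is spanned by $\mu(u_1\cdots u_{k-1})$ and $\mu(u_1)u_2\cdots u_{k-1}$, and
$$\log|(M/H)_k|\le(d_{2k}-2)+2.$$

The map $c\mapsto\nu(c,x)$ factors through $\bar\Lambda$. It kills $\partial\bar\Lambda$ and $Z$, by (\ref{nu}) and the laws in three variables. These two spaces intersect trivially, as one sees by taking traces. By Lemma \ref{image},
$$\log|H_k|\le(d_{2k}-2)-d_{2k-1}-(d_{2k-2}-2)=d_{2k-1}.$$
So $M_k$ has order at most $2^{d_{2k}+d_{2k-1}}$ modulo $L$. This is already its order modulo $K$. \eop

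The main result now follows by collecting the counts.

\begin{theo}
For every $m\ge1$, the group $B(m,4)$ has order $2^e$, where
$$e=\frac{(4+2\sqrt2)^m-(4-2\sqrt2)^m}{4\sqrt2}+(m-1)2^m+1-\binom m2-\binom m3-\binom m4.$$
\end{theo}
\pf For $k\ge5$, Lemma \ref{count}, Proposition \ref{ring}(c) and Lemmas \ref{upperL} and \ref{upperK} give
$$\log|B_k|=2d_{2k}+d_{2k-1}+2k-2=d_{2k+1}+2k-1.$$
By (\ref{small}), the last expression is also correct for $k=1$, and too large by one for $k=2,3,4$. Substitute in (\ref{comp}), and use (\ref{closed}) and the binomial theorem. \eop

\noindent{\bf Remark}. The first new values are $|B(6,4)|=2^{18191}$ and $|B(7,4)|=2^{123046}$.

\end{document}
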